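\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\s}{\mathfrak{s}}

\title[Periods and good reduction]{Periods and good reduction of Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Shafarevich finiteness conjecture for varieties whose Frobenius eigenvalues at one prime are distinct up to roots of unity. For such members of a family of Calabi--Yau threefolds, we prove finiteness unless the third cohomology contains a Hodge substructure of one of certain exceptional dimensions. This covers every family with \(h^{2,1}\le14\), and quintic threefolds with simple Hodge structure. We also prove finiteness for hypersurfaces with maximal Galois image, in every dimension and degree.
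\end{abstract}
\maketitle

\section{Introduction}

The periods of a family of Calabi--Yau varieties solve a system of linear differential equations. For complete intersections in toric varieties, Lee and Zhang \cite{LZ} identify the local solutions of the relevant \(A\)-hypergeometric system with a relative homology group. On a \(p\)-adic disc, the local solutions of the Gauss--Manin system are identified with crystalline cohomology, and so carry a Frobenius operator. This note uses that operator to study the integral points of the parameter space.

Fix a number field \(K\) and a finite set \(S\) of its primes. The Shafarevich conjecture for hypersurfaces predicts that only finitely many smooth hypersurfaces of given dimension and degree over \(K\) have good reduction outside \(S\). It is known in Hodge level at most one \cite{JL}, and for quartic surfaces and cubic fourfolds \cite{An}, by reduction to Faltings' theorem \cite{Fa1}. Lawrence and Venkatesh \cite{LV} proved that the hypersurfaces with good reduction are not Zariski dense when the dimension and degree are large. None of these results applies to quintic threefolds.

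Call a variety \emph{regular} if, at one prime of good reduction, no two Frobenius eigenvalues on its middle primitive cohomology differ by a root of unity. The prime may depend on the variety. Our results include the following.

\begin{theorem*}
Each of the following sets meets only finitely many \(\overline K\)-isomorphism classes.
\begin{enumerate}
\item The regular quintic threefolds over \(K\) with good reduction outside \(S\) whose third cohomology is a simple rational Hodge structure.
\item The regular fibres over \(S\)-integral points in a smooth projective family of Calabi--Yau threefolds with \(h^{2,1}\le14\).
\item The smooth hypersurfaces over \(K\) of given dimension and degree \(d\ge3\), with good reduction outside \(S\) and maximal Galois image.
\end{enumerate}
\end{theorem*}

This falls short of the full conjecture. We cannot remove the regularity hypothesis, and we say nothing about varieties, such as the Fermat quintic, which violate it.

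The method is that of Lawrence and Venkatesh. From \cite{LV} we take the use of \(p\)-adic period maps and of the Ax--Schanuel theorem \cite{BT}, and the use of purity to control Galois-stable flags. Lawrence and Sawin \cite{LS} adapted the method to a general structure group, and Baldi, Klingler and Ullmo \cite{BKU} applied it to subvarieties with full monodromy. We add two things. First, we choose \(p\) \emph{after} fixing the Frobenius polynomials, so that the centralizer of the crystalline Frobenius is a torus. Second, we check the resulting inequality on subvarieties with \emph{arbitrary} monodromy, which is what turns non-density into finiteness. The representations which occur are those of Calabi--Yau threefold type, classified in \cite{FL,HR}; we rederive the part that we need.

Section~\ref{sec:main} states the theorems. Section~\ref{sec:prime} chooses the prime, and Section~\ref{sec:period} collects facts on period maps. Section~\ref{sec:lemma} derives an inequality from the density of integral points. Section~\ref{sec:roots} shows that this inequality fails outside the exceptional cases, and Section~\ref{sec:proof} concludes.

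\section{Regular points}\label{sec:main}

\begin{situation}\label{sit:family}
We fix the following data.
\begin{enumerate}
\item \(\OS\) is the ring of \(S\)-integers of \(K\), and \(G_K\) is the absolute Galois group.
\item \(B\) is a separated \(\OS\)-scheme of finite type, and \(\mathcal X\to B\) is a polarized smooth projective family with geometrically connected fibres \(X_y\) of dimension \(n\).
\item \(V\) is the primitive cohomology of the fibres in degree \(n\), of rank \(b\). Subscripts indicate the fibre and the cohomology theory.
\item For \(y\in B(\OS)\) and \(v\notin S\), \(P_{y,v}\in\mathbb Z[T]\) is the characteristic polynomial of the geometric Frobenius at \(v\) on \(V_{y,\ell}\), where \(v\nmid\ell\).
\end{enumerate}
\end{situation}

\begin{definition}
A point \(y\in B(\OS)\) is \emph{regular} if, for some \(v\notin S\), the roots \(a_1,\dots,a_b\) of \(P_{y,v}\) are such that no \(a_i/a_j\) with \(i\ne j\) is a root of unity. It has \emph{maximal Galois image} if, for some \(\ell\), the Zariski closure of the image of \(G_K\) contains \(\mathrm{Sp}(V_{y,\ell})\) for \(n\) odd, or \(\mathrm{SO}(V_{y,\ell})\) for \(n\) even.
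\end{definition}

\begin{remark}\label{rem:max}
Maximal Galois image implies regularity. Indeed, extensions of \(\Q_\ell\) of bounded degree contain only finitely many roots of unity. The condition on the eigenvalues therefore defines a nonempty open subset of \(G_K\), and Chebotarev's theorem applies.
\end{remark}

A \emph{Calabi--Yau threefold} is a smooth projective threefold with trivial canonical bundle and \(\mathrm H^1(\mathcal O)=0\). Call an integer \(N\) \emph{exceptional} if
\[
N\ge32\quad\text{and \(N\) is divisible by one of }16,\ 20,\ 24,\ 28,\ 54.
\]
Call a Calabi--Yau threefold \(X\) over \(K\) exceptional if there is an exceptional \(N\) such that, for every \(\sigma\colon K\to\C\), the Hodge structure \(\mathrm H^3(X_\sigma,\Q)\) has a substructure of dimension \(N\) containing \(\mathrm H^{3,0}\). These integers come from Shimura varieties which are not of abelian type.

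\begin{theorem}\label{thm:cy}
In Situation~\ref{sit:family}, assume that the fibres are Calabi--Yau threefolds. Then the non-exceptional fibres over regular points of \(B(\OS)\) fall into finitely many \(\overline K\)-isomorphism classes.
\end{theorem}

We say that a hypersurface has good reduction outside \(S\) if it is the generic fibre of a smooth hypersurface in \(\mathbb P^{n+1}_{\OS}\).

\begin{theorem}\label{thm:hyp}
Let \(n\ge1\) and \(d\ge3\). The hypersurfaces of dimension \(n\) and degree \(d\) over \(K\) with good reduction outside \(S\) and maximal Galois image fall into finitely many \(\overline K\)-isomorphism classes.
\end{theorem}

\subsection*{An application}

\begin{corollary}
The conclusion of Theorem~\ref{thm:cy} holds for
\begin{enumerate}
\item all regular fibres, if \(h^{2,1}\le14\);
\item all regular fibres such that \(\mathrm H^3(X_\sigma,\Q)\) is simple for some \(\sigma\), if the fibres are quintics or complete intersections of type \((3,3)\), \((2,2,3)\) or \((2,2,2,2)\).
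\end{enumerate}
\end{corollary}

\begin{proof}
In the first case \(b\le30\). In the second case \(b\) is \(204\), \(148\), \(148\) or \(132\), and none of these is exceptional.
\end{proof}

\section{Choosing the prime}\label{sec:prime}

\begin{lemma}\label{lem:prime}
The regular points of \(B(\OS)\) can be divided into finitely many classes with the following property. For each class there are infinitely many primes \(p\), split completely in \(K\), such that
\begin{enumerate}
\item the semisimplification of \(V_{y,p}\) is the same for all \(y\) in the class;
\item \(P_{y,v}\) has distinct roots for all \(y\) in the class and all \(v\mid p\).
\end{enumerate}
The same holds after any finite extension of \(K\).
\end{lemma}

\begin{proof}
Fix \(\ell\). By Faltings' lemma \cite[Lemma 2.3]{LV}, the representations \(V_{y,\ell}\) have finitely many semisimplifications. Divide the points accordingly. Within a class, \(P_{y,v}\) is independent of \(y\) for \(v\nmid\ell\). This gives (1) for every \(p\), and reduces (2) to a single point \(y\).

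Let \(v_0\) be a prime showing that \(y\) is regular, and choose \(\ell'\) prime to \(v_0\). Let \(\Gamma\) be the Zariski closure of the image of \(G_K\) on \(V_{y,\ell'}\). Choose a number field \(K'\), Galois over \(\Q\) and containing the given extension of \(K\), such that \(G_{K'}\) maps into \(\Gamma^0\).

A power of the Frobenius at \(v_0\) lies in \(\Gamma^0\) and has distinct eigenvalues. So the discriminant of the characteristic polynomial is a nonzero function on \(\Gamma^0\). Every open subgroup of \(G_{K'}\) has Zariski dense image in \(\Gamma^0\), so the zeros of this function have Haar measure zero in the image of \(G_{K'}\). By \cite{Se}, the primes of \(K'\) at which it vanishes have density zero. Hence almost all primes split completely in \(K'\), in the sense of density, satisfy (2).
\end{proof}

Regularity is used only through this lemma. We may therefore enlarge \(K\) and \(S\), and lift points to covers of the base, while continuing to call them regular.

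\section{Monodromy and period maps}\label{sec:period}

\begin{situation}\label{sit:Z}
In Situation~\ref{sit:family}, assume that \(B\) is smooth over \(\OS\) and that \(Z=B_K\) is geometrically connected. Assume also that the Zariski closure \(H\) of the geometric monodromy of \(V\) is connected. Let \(m\) be the generic rank of the period map, and assume \(m>0\). This rank is computed by the algebraic Gauss--Manin connection, so it does not depend on the embedding \(\sigma\colon K\to\C\).
\end{situation}

The group \(H\) is semisimple \cite{De1}, and it is nontrivial because \(m>0\). Its Lie algebra \(\h\) is the annihilator of the invariant tensors in the spaces \(V^{\otimes k}\). By the theorem of the fixed part, these tensors are the images of the cohomology of smooth compactifications of the fibre powers of \(\mathcal X_K\to Z\).

The comparison isomorphisms are functorial, so they respect \(\h\). Thus \(\h_{\mathrm{dR}}\) is a flat subbundle of \(\mathrm{End}(V_{\mathrm{dR}})\) defined over \(K\). For \(y\in B(\OS)\), the algebra \(\h_{y,p}\) is stable under \(G_K\), and at \(v\mid p\), \(v\notin S\), the crystalline comparison \cite{Fa3} carries it to \(\h_{y,\mathrm{dR}}\otimes K_v\).

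Given \(\sigma\), the Hodge decomposition of \(\h_\C\) is the eigenspace decomposition \(\bigoplus\h^k\) of \(\mathrm{ad}\,\mu\) for an element \(\mu\in\h_\C\), with \(F^k\h=\bigoplus_{i\ge k}\h^i\). The local period map \(\Phi\) takes values in the flag variety \(\check D\) of conjugates of \(F\), and \(\dim\check D=\dim\h^{<0}\).

\begin{lemma}\label{lem:abelian}
Assume that \(B(\OS)\) is Zariski dense in \(Z\), and fix \(\sigma\).
\begin{enumerate}
\item Every polarized variation of Hodge structure of type \(\{(2,1),(1,2)\}\) with a lattice on \(Z_\sigma\) has finite monodromy.
\item No \(\Q\)-simple factor of \((H^{\mathrm{ad}},\mu)\) is a connected Shimura datum of abelian type.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise a finite \'etale cover of \(Z_\sigma\) has a nonconstant map to a fine moduli space of polarized abelian varieties. This map is algebraic by Borel's theorem. By the Chevalley--Weil theorem, the integral points lift to integral points of the cover over a fixed number field. The map spreads out over a finitely generated normal subring of \(\C\), over which the moduli space has finitely many points \cite{Fa2}. So the lifted points lie in finitely many fibres, contrary to density.
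\end{proof}

We recall from \cite[\S2.3]{De2} when a \(\Q\)-simple factor on which \(\mathrm{ad}\,\mu\) has eigenvalues in \(\{-1,0,1\}\) is of abelian type. This always holds in types \(A\), \(B\) and \(C\). It holds in type \(D_k\), \(k\ge5\), if \(\mu\) is nonzero on only one complex factor. It holds in type \(D_4\) if there is only one complex factor and the Galois group fixes the node of \(\mu\).

\begin{lemma}\label{lem:AS}
Let \(Y\subset\check D\) be Zariski closed, of codimension at least \(m\). Then the germ of \(\Phi^{-1}(Y)\) at any point lies in a proper algebraic subvariety of \(Z_\sigma\).
\end{lemma}

\begin{proof}
Let \(U\) be a component of the germ. The Ax--Schanuel theorem \cite[Theorem 1.1]{BT}, applied to \(Z_\sigma\times Y\), says that \(U\) lies in a proper algebraic subvariety if \(\dim U>\dim Z-\operatorname{codim}Y\). So assume \(\dim U\le\dim Z-m\).

We may also assume that \(U\) is not contained in the proper algebraic subset where \(\Phi\) has rank less than \(m\). The fibre of \(\Phi\) through a general point of \(U\) then has dimension \(\dim Z-m\) and lies in \(U\). Hence \(\Phi\) is constant on \(U\). The components of the fibres of a period map are algebraic \cite{CDK}, and they are proper subvarieties since \(m>0\).
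\end{proof}

\section{A lemma}\label{sec:lemma}

Let \(\q=\lv\oplus\uu\) be a parabolic subalgebra of \(\h_\C\), possibly \(\h_\C\) itself, with nilradical \(\uu\). Assume that the Levi factor \(\lv\) contains a Cartan subalgebra containing \(\mu\). Let \(r\) be the sum of the ranks of the simple factors of \(\lv\) on which \(\mathrm{ad}\,\mu\ne0\). Writing \(\alpha\in\uu\) for the roots of \(\uu\), put
\[
w(\q)=\sum_{\alpha\in\uu}\alpha(\mu),\qquad
\kappa(\q)=\#\{\alpha\in\uu:\alpha(\mu)>0\}+\dim\lv^{<0}-r.
\]
A nontrivial flag variety of a simple group has dimension at least the rank. Hence \(\dim\lv^{<0}\ge r\).

\begin{lemma}\label{lem:key}
In Situation~\ref{sit:Z}, assume that the regular points of \(B(\OS)\) are Zariski dense in \(Z\). Then, for some \(\sigma\colon K\to\C\), there is such a \(\q\) with
\[
w(\q)\ge0\qquad\text{and}\qquad\kappa(\q)<m.
\]
\end{lemma}

\begin{proof}
If a Zariski dense set is divided into finitely many parts, one part is dense. We use this repeatedly. Start with a dense class \(\Sigma\) of Lemma~\ref{lem:prime}, and an odd prime \(p\) as in that lemma which lies under no prime of \(S\). All coefficients are extended to \(\Qp\).

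\emph{Step 1: the Galois side.} For \(y\in\Sigma\), choose a minimal \(G_K\)-stable parabolic subalgebra \(\q_y\subset\h_{y,p}\). Let \(\uu_y\) be its nilradical, and \(\s_y\) its quotient by its radical. Let \(\Gamma_y\) be the Zariski closure of the image of \(G_K\) in \(\mathrm{Aut}(\s_y)\).

The group \(\Gamma_y\) stabilizes no proper parabolic subalgebra, so it is reductive by \cite{BoT}. Thus \(\s_y\) is a semisimple subquotient of the representation \(\mathrm{End}(V_{y,p})\). By Lemma~\ref{lem:prime}(1), it has finitely many possible isomorphism classes as a representation.

Fix one of these, and hence the group \(\Gamma=\Gamma_y\). Fix also the isomorphism class \(\s\) of the semisimple Lie algebra. The homomorphisms \(\Gamma\to\mathrm{Aut}(\s)\) inducing the given representation form a variety of finite type. Each conjugacy class in it is open, because \(\mathrm H^1(\Gamma,\s)=0\). So there are finitely many classes, and we may assume that all the \(\s_y\) are isomorphic as Lie algebras with \(G_K\)-action.

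\emph{Step 2: purity.} The character \(\det\uu_y\) is crystalline above \(p\) and pure of weight zero. Its transfer to \(G_\Q\) is a power of the cyclotomic character times a character of finite order, and purity forces the power to be zero. Hence the Hodge--Tate weights of \(\det\uu_y\) at the primes above \(p\) add up to zero. There is therefore a prime \(v\mid p\) with
\begin{equation}\label{eq:purity}
\sum_k k\dim\mathrm{gr}_F^k D_{\mathrm{cris},v}(\uu_y)\ge0.
\end{equation}
We may assume that \(v\) is independent of \(y\), and that \(\Sigma\) lies in one residue disc at \(v\).

\emph{Step 3: the crystalline side.} On this disc, parallel transport identifies each \(V_{y,\mathrm{dR}}\otimes K_v\) with the primitive crystalline cohomology of the common special fibre \cite[\S3]{LV}. We obtain one Lie algebra \(\h\), one Frobenius \(\varphi\), and filtrations \(F_y\in\check D\) which depend analytically on \(y\).

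Since \(K_v=\Q_p\), the operator \(\varphi\) is linear. Its characteristic polynomial on \(V\) is \(P_{y,v}\) \cite{KM}, which has distinct roots. Hence \(\varphi\) is semisimple, and its connected centralizer \(T\) in \(H\) is a torus.

Only finitely many parabolic subalgebras \(\q\) are \(\varphi\)-stable. Indeed, the fixed locus of \(\varphi\) in the variety of parabolic subalgebras is smooth and projective. Its tangent space \((\h/\q)^\varphi\) is the image of \(\mathrm{Lie}\,T\). Each component is thus homogeneous under a torus, and so is a point.

We may therefore assume that \(\q=D_{\mathrm{cris},v}(\q_y)\) is independent of \(y\). By the Bruhat decomposition, we may also assume that all the \(F_y\) lie in one orbit \(O\subset\check D\) of the corresponding parabolic group. Any two parabolic subalgebras contain a common Cartan subalgebra. So we can split a filtration in \(O\) by an element \(\mu\), and write \(\q=\lv\oplus\uu\), as above. Then \eqref{eq:purity} says that \(w(\q)\ge0\).

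\emph{Step 4: counting dimensions.} Taking the induced filtration maps \(O\) to a flag variety of \(\s=\q/\mathrm{rad}\,\q\). The fibres are orbits of the unipotent radical, of dimension \(\#\{\alpha\in\uu:\alpha(\mu)<0\}\).

By Step 1, the filtered Lie algebras with Frobenius \((\s,\varphi,F_y)\) are all isomorphic. So the induced filtrations lie in one orbit of the centralizer of \(\varphi\) in \(\mathrm{Aut}(\s)\). The Lie algebra of this centralizer is a quotient of \(\q^\varphi\), so its identity component is a torus. The orbit thus has dimension at most \(r\). Since
\[
\dim\check D=\#\{\alpha\in\uu:\alpha(\mu)\ne0\}+\dim\lv^{<0},
\]
all the \(F_y\) lie in a closed subset \(Y\subset\check D\) of codimension at least \(\kappa(\q)\).

\emph{Step 5: transcendence.} Suppose that \(\kappa(\q)\ge m\). The preimage of \(Y\) in the closed polydisc of radius \(|p|\) containing \(\Sigma\) has finitely many geometrically irreducible components. One of them, say \(U\), contains a Zariski dense subset of \(\Sigma\). Choose \(y\) in this subset, and an isomorphism \(\Qp\simeq\C\). Together with \(v\), this determines \(\sigma\).

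In a basis of \(V_{y,\mathrm{dR}}\), the \(p\)-adic and complex period maps have the same Taylor series at \(y\), since both are obtained by solving the Gauss--Manin system. Choose an affine open subset of \(Z\) containing the polydisc. By Lemma~\ref{lem:AS}, some nonzero regular function on it, with coefficients in \(\C\simeq\Qp\), lies in the ideal of the formal germ of \(\Phi^{-1}(Y)\) at \(y\). This function vanishes on \(U\) near \(y\), hence on all of \(U\). This contradicts density.
\end{proof}

\section{Root computation}\label{sec:roots}

In this section we are in Situation~\ref{sit:Z}, the fibres are Calabi--Yau threefolds, \(B(\OS)\) is Zariski dense, and \(\sigma\) is fixed. Contraction with a holomorphic \(3\)-form identifies \(\mathrm H^1(T_X)\) with \(\mathrm H^{2,1}\). So the differential of the period map is determined by its action on \(\mathrm H^{3,0}\).

The isotypic components of the rational local system \(V\) are variations of Hodge structure. Let \(V_1\) be the one containing \(\mathrm H^{3,0}\). It is nontrivial since \(m>0\), and Lemma~\ref{lem:abelian}(1) gives
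\begin{equation}\label{eq:split}
V=V_1\oplus V^H.
\end{equation}

The Hodge grading of \(V_\C\) differs from \(\mu\) by an operator commuting with \(\h\). So \(V_{1,\C}\) is a sum of graded irreducible \(\h_\C\)-modules. They are Galois conjugate to each other, and their isomorphism classes occur with equal multiplicities. The \emph{level} of a module is the difference between the largest and smallest eigenvalues of \(\mu\) on it.

Let \(W\) be the summand containing \(\mathrm H^{3,0}\). Then \(\overline W\simeq W^*\) contains \(\mathrm H^{0,3}\), and all other summands have level at most \(1\). If \(W\) has level \(3\), then \(W=\overline W\) and \(W\) is symplectic. In all cases
\begin{equation}\label{eq:m}
1\le m\le\dim W^{2,1}.
\end{equation}

\begin{lemma}\label{lem:list}
The group \(H^{\mathrm{ad}}\) is \(\Q\)-simple. Exactly one complex simple factor \(\h_0\) acts nontrivially on \(W\). On the other factors \(\h_j\), the eigenvalues of \(\mathrm{ad}\,\mu\) lie in \(\{-1,0,1\}\). Moreover, one of the following holds.
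\begin{enumerate}
\item[(a)] \(\h_0=\mathfrak{sl}(W)\), with Hodge numbers \((1,a,c)\), \(a,c\ge1\).
\item[(b)] \(\h_0=\mathfrak{sp}(W)\), with Hodge numbers \((1,2g,1)\).
\item[(c)] \(\h_0=\mathfrak{sp}(W)\), with Hodge numbers \((1,h,h,1)\).
\item[(d)] \(\h_0=\mathfrak{so}(W)\), with Hodge numbers \((1,2k-2,1)\), \(k\ge8\), and \(\dim\h_j^{-1}=k(k-1)/2\) for some \(j\ne0\).
\item[(e)] \(\dim V_1\) is exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a simple Lie algebra, a dominant coweight \(\mu=\sum n_j\varpi_j^\vee\), and an irreducible module of highest weight \(\lambda=\sum\lambda_i\omega_i\). Its level is
\[
\sum_{i,j}\lambda_in_jc_{ij},\qquad c_{ij}=\langle\omega_i+\omega_i^*,\varpi_j^\vee\rangle\in\mathbb Z_{\ge1}.
\]
If the top eigenspace of \(\mu\) is a line, then \(n_i\ge1\) whenever \(\lambda_i\ne0\). Up to isomorphisms of diagrams, the nodes with \(c_{ii}\le3\) are the following, in Bourbaki's numbering:
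\[
\begin{array}{c|l}
c_{ii}=1&(A_k,1)\\
c_{ii}=2&(A_k,2)\ (k\ge3),\ (B_k,1),\ (C_k,1),\ (D_k,1),\ (D_5,5),\ (E_6,1)\\
c_{ii}=3&(A_k,3)\ (k\ge5),\ (B_3,3),\ (C_3,3),\ (D_6,6),\ (D_7,7),\ (E_7,7).
\end{array}
\]

Call a complex simple factor \emph{large} if \(\mathrm{ad}\,\mu\) has an eigenvalue at least \(2\) on it. Its nontrivial modules have level at least \(2\), so it acts nontrivially on \(W\). A factor \(\mathfrak{sl}_2\) is never large. Otherwise it would have no part of degree \(-1\), and by Griffiths transversality its subalgebra \(F^0\) would be flat, hence an ideal.

Suppose that at least two factors act nontrivially on \(W\). Each tensor factor of \(W\) has positive level, so one has level \(1\), and it is a standard module of type \(A\). By Lemma~\ref{lem:abelian}(2), the corresponding \(\Q\)-simple factor has a large complex factor. Then \(W\) has level \(3\) and is self-dual. So the standard module is self-dual and the type is \(A_1\), which is a contradiction.

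Thus only one factor \(\h_0\) acts on \(W\), and no other factor is large. Since \(H\) acts faithfully on \(V_1\), all factors are Galois conjugate to \(\h_0\).

Now let \(\lambda\) be the highest weight of \(W\). By \eqref{eq:m}, there is an \(i\) with \(\lambda_i\ne0\) and \(n_i=1\). If \(\sum n_j\ge2\), then \(\lambda=\omega_i\), and \(c_{ii}\) is smaller than the level. In level \(2\) this gives (a). In level \(3\) the module is symplectic and the rank is at least \(2\), which gives (c).

Otherwise \(\mu=\varpi_i^\vee\) on \(\h_0\). The large cases in the table are \((C_k,1)\), which gives (b), and \((B_3,3)\), which is excluded because the module is not symplectic. The other cases of types \(A\), \(B\) and \(C\) are of abelian type, and are excluded by Lemma~\ref{lem:abelian}(2). The module \((D_7,7)\) is not self-dual.

There remain \((D_k,1)\), \((D_5,5)\), \((E_6,1)\) in level \(2\), and \((D_6,6)\), \((E_7,7)\) in level \(3\). In level \(2\), the only summands of level greater than \(1\) are \(W\) and \(\overline W\). Counting Galois conjugates, we find that \(\dim V_1\) is a multiple of \(4k\), \(32\), \(54\), \(32\), \(56\) respectively. The last four cases give (e).

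Consider \((D_k,1)\). If \(\dim V_1=4k\), there is only one factor and the Galois group fixes the node of \(\mu\), so the datum is of abelian type. Hence \(\dim V_1\ge8k\), and \(4\le k\le7\) gives (e). For \(k\ge8\), Lemma~\ref{lem:abelian}(2) shows that \(\mu\) is nonzero on another factor \(\h_j\). The vector module of \(\h_j\) has level \(1\), so \(\mu\) corresponds there to a spin node. This is (d).
\end{proof}

\begin{lemma}\label{lem:count}
In cases \textup{(a)--(d)}, \(w(\q)\ge0\) implies \(\kappa(\q)\ge m\).
\end{lemma}

\begin{proof}
Use the subscript \(j\) for the part belonging to \(\h_j\). Let \(u_j^+\) and \(u_j^-\) count the roots of \(\uu_j\) which are positive and negative on \(\mu\), and put \(e_j=\dim\lv_j^{<0}-r_j\ge0\). Then \(\kappa=\sum(u_j^++e_j)\). For \(j\ne0\) we have \(w_j=u_j^+-u_j^-\). So \(w\ge0\) gives
\begin{equation}\label{eq:first}
\kappa\ge u_0^++e_0+\max(0,-w_0).
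\end{equation}

Suppose that \(\q_0\ne\h_0\), and that \(\alpha(\mu)\le2\) for all \(\alpha\in\uu_0\). Each root of \(\uu_0\) then contributes a nonnegative amount to \(u_0^+-w_0/2\), and those with \(\alpha(\mu)=\pm1\) contribute \(1/2\). Also \(e_0\ge(\dim\lv_0^{-1}-r_0)/2\) and \(r_0\le\operatorname{rk}\h_0-1\). Under this supposition we obtain
\begin{equation}\label{eq:half}
\kappa\ge\tfrac12\bigl(\dim\h_0^{-1}-\operatorname{rk}\h_0+1\bigr).
\end{equation}

\emph{Case} (b), \emph{and case} (a) \emph{with \(c=1\).} In case (a) put \(g=a\); then \(m\le g\) by \eqref{eq:m}. In case (b), the differential of the period map has as image in \(\h_0^{-1}\) an abelian subspace of dimension \(m\). The bracket on \(\h_0^{-1}\) is a symplectic form of rank \(2g\), so again \(m\le g\).

In both cases there is a unique root \(\theta\) with \(\theta(\mu)=2\), and the roots with \(\alpha(\mu)=1\) form \(g\) pairs \(\{\alpha,\theta-\alpha\}\).
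\begin{itemize}
\item If \(\theta\in\uu_0\), each pair meets \(\uu_0\). So \(u_0^+\ge g\).
\item If \(-\theta\in\uu_0\), then \(u_0^-\ge g\) in the same way, and \(w_0\le u_0^+-u_0^-\). So \(u_0^+-w_0\ge g\).
\item If \(\theta\in\lv_0\), let \(g'\) be the number of pairs in \(\lv_0\). Each other pair meets \(\uu_0\), so \(u_0^+\ge g-g'\). The only simple factor of \(\lv_0\) on which \(\mu\) acts is \(\mathfrak{sl}_{g'+2}\) or \(\mathfrak{sp}_{2g'+2}\). So \(e_0=(2g'+1)-(g'+1)=g'\).
\end{itemize}
In each case \eqref{eq:first} gives \(\kappa\ge g\ge m\).

\emph{Case} (a) \emph{with \(c\ge2\).} Here \(m\le a\), the rank is \(a+c\), \(\dim\h_0^{-1}=a+ac\) and \(\dim\h_0^{-2}=c\). If \(\q_0=\h_0\), then \(e_0=ac\ge a\). Otherwise \eqref{eq:half} gives \(\kappa\ge(c(a-1)+1)/2>a-1\), and \(\kappa\) is an integer.

\emph{Case} (c). Here \(m\le h\), the rank is \(h+1\), and \(\mu=(\frac32,\frac12,\dots,\frac12)\). The parts of degrees \(-1,-2,-3\) have dimensions \(h+h(h+1)/2\), \(h\) and \(1\). If \(\q_0=\h_0\), then \(e_0=\dim\h_0^{-1}\ge h\). If \(2\varepsilon_1\in\uu_0\), each of the \(h\) pairs \(\{\varepsilon_1-\varepsilon_i,\varepsilon_1+\varepsilon_i\}\) meets \(\uu_0\), so \(u_0^+\ge h\). Otherwise \eqref{eq:half} applies, and gives \(\kappa\ge h(h+1)/4>h-1\).

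\emph{Case} (d). Here \(m\le2k-2\), and all roots satisfy \(|\alpha(\mu)|\le1\). So \(w\ge0\) gives
\[
\kappa\ge\sum_j\bigl(\tfrac12(u_j^++u_j^-)+e_j\bigr).
\]
If \(\delta_j=\dim\h_j^{-1}\) is nonzero, the \(j\)-th term is at least \((\delta_j-k+1)/2\). For \(\q_j\ne\h_j\) this follows from \(r_j\le k-1\). For \(\q_j=\h_j\) the term equals \(\delta_j-k\), which is at least \(1\). Using the two factors with \(\delta_j=2k-2\) and \(\delta_j=k(k-1)/2\), we get
\[
\kappa\ge\frac{k-1}{2}+\frac{(k-1)(k-2)}{4}=\frac{k(k-1)}{4}\ge2k-2,
\]
because \(k\ge8\).
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Both proofs begin with the same reduction. Let \(\Sigma\) be the set of integral points in question; in Theorem~\ref{thm:hyp}, \(B\) is the space of smooth hypersurfaces. Let \(Z\) be an irreducible component of the Zariski closure of \(\Sigma\) in \(B_K\). It is geometrically irreducible, since its rational points are dense.

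Replace \(Z\) by a resolution of singularities, and then by a finite \'etale cover on which the monodromy group is connected. After enlarging \(K\) and \(S\), a dense subset of \(\Sigma\) lifts to integral points, by properness and the Chevalley--Weil theorem.

It suffices to show that \(m=0\). In the cases treated below, the infinitesimal Torelli theorem then shows that the Kodaira--Spencer map vanishes, so all geometric fibres over \(Z\) are isomorphic. As there are finitely many components, the theorems follow. We therefore assume that \(m>0\), so that we are in Situation~\ref{sit:Z}.

\begin{proof}[Proof of Theorem~\ref{thm:cy}]
Lemma~\ref{lem:key} gives \(\sigma\) and \(\q\) with \(w(\q)\ge0\) and \(\kappa(\q)<m\). By Lemmas~\ref{lem:list} and~\ref{lem:count}, the integer \(N=\dim V_1\) is exceptional. By \eqref{eq:split}, \(N=b-\dim V^H\), which does not depend on \(\sigma\). So for every embedding, \(V_1\) gives a Hodge substructure of dimension \(N\) containing \(\mathrm H^{3,0}\) in every fibre. The fibres over the points of \(\Sigma\) on \(Z\) are thus exceptional, which is a contradiction.
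\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Let \(h_0,\dots,h_L\) be the nonzero Hodge numbers of \(V\). If \(L\le1\), or if \((n,d)\) is \((2,4)\) or \((4,3)\), the theorem holds without any hypothesis on the Galois image \cite{JL,An}. We exclude these cases.

Let \(R\) be the Jacobian ring of a fibre. By Griffiths' theorem, \(h_i=\dim R_{a+id}\) for some \(0\le a<d\). The Hilbert function of \(R\) is symmetric and unimodal. With \(M=\dim R_d\), we therefore have \(m\le M\le h_i\) for \(0<i<L\).

For \(y\in\Sigma\), the nonzero algebra \(\h_{y,\ell}\) is normalized by the Galois image. So it is an ideal of the simple algebra \(\mathfrak{sp}(V)\) or \(\mathfrak{so}(V)\), and hence equals that algebra. By Remark~\ref{rem:max}, Lemma~\ref{lem:key} applies, and gives \(\q\) with \(w(\q)\ge0\) and \(\kappa(\q)<m\). Every root satisfies \(|\alpha(\mu)|\le L\). Thus, among the roots of \(\uu\) which are nonzero on \(\mu\), a proportion at least \(1/(L+1)\) are positive. Since \(r\le b/2\), we get
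\[
(L+1)\,\kappa(\q)\ge\dim\check D-b/2.
\]
We obtain a contradiction by showing that the right side is at least \((L+1)M\).

Suppose that \(L=2\). If \(a=0\), then \((n+2)(d-2)=2d\) with \(n\) even, and we are in an excluded case. So \(a\ge1\) and \(h_0\ge\dim R_1\ge4\). Then
\[
\dim\check D-b/2=h_0h_1+\tfrac12h_0(h_0-1)-h_0-\tfrac12h_1\ge3h_1\ge3M.
\]

Suppose that \(L\ge3\). Then either \(n\ge4\), or \(n=3\) and \(d\ge5\). In both cases \(M\ge\dim R_3\ge20\), so \(b\ge2M\ge40\). For every \(i\) we have \(b-h_i\ge(L-2)M+2\). Hence
\[
\dim\check D\ge\tfrac14\sum_ih_i(b-h_i)-\tfrac14b\ge\tfrac14b\bigl((L-2)M+1\bigr).
\]
It follows that
\[
\dim\check D-b/2\ge10\bigl((L-2)M-1\bigr)\ge4(L-2)M\ge(L+1)M.\qedhere
\]
\end{proof}

\end{document}
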